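# The matrix Cauchy law for resolvents: all symmetry classes, locally regular potentials, and finite variance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fyodorov, Khoruzhenko and Nock proved that finite blocks of the resolvent of a unitary invariant random matrix, at a real bulk energy, converge to a matrix Cauchy law. They left the cases β = 1, 4 open. We prove the law for β = 1, 2, 4, assuming only that the confining potential has a Lipschitz derivative near the given energy. We also prove it at every bulk energy for Wigner matrices whose entries have only a finite variance. Under Lindeberg's condition alone, it holds outside a set of energies of vanishing measure. In each case, convergence of the local eigenvalue process to Sine$_\beta$ follows as a corollary.

## 1. Introduction

### 1.1 Setting

Let $\mathbb F=\mathbb R,\mathbb C,\mathbb H$ for $\beta=1,2,4$. Let $\mathrm{Herm}_M$ and $U(M,\mathbb F)$ be the Hermitian and unitary $M\times M$ matrices over $\mathbb F$. Quaternions are represented by complex $2\times2$ matrices, and complex scalars act in this representation. Eigenvalues, traces and determinants of quaternion Hermitian matrices count each Kramers pair once.

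The *standard Cauchy matrix* $\mathsf C_M\in\mathrm{Herm}_M$ has density proportional to
$$\det(1+K^2)^{-(\beta M+2-\beta)/2}.$$
For $H\in \mathrm{Herm}_N$ put $G(z)=(H-z)^{-1}$, with $G(E)=0$ if $H-E$ is singular. For $W\in\mathbb F^{N\times M}$, the *$K$-matrix* is $W^*G(E)W$. (The opposite sign is used in [FKN].) We call $W$ *Gaussian* if it is independent of $H$ and has independent centred isotropic Gaussian entries with $\mathbb E|W_{ia}|^2=1/N$. Throughout, $M$ is fixed and $N\to\infty$.

### 1.2 Previous results

Brouwer [B] showed that the $K$-matrix is Cauchy when $H$ itself is Cauchy, and conjectured that this is universal. Equivalently, the scattering matrix follows the Poisson kernel.

- Fyodorov, Khoruzhenko and Nock [FKN] proved the conjecture for $\beta=2$ invariant ensembles with polynomial potentials. They noted that [BS] allows more general unitary invariant weights.
- Fyodorov and Nock [FN] obtained partial results for the GOE with $M=2$, including the law of one off-diagonal entry.
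- Aizenman and Warzel [AW] proved a general scalar ($M=1$) Cauchy law.

I know of no proof of the full matrix law for $\beta=1,4$ beyond the Cauchy ensemble, or for non-Gaussian Wigner matrices in any class.

More is known about the related problem of bulk eigenvalue universality. For $\beta=1,4$ it holds for generic analytic multi-cut potentials [S] and regular one-cut $C^4$ potentials [BEY, LSY]. For Wigner matrices, the weakest moment assumption I know is Aggarwal's $2+\varepsilon$ moments [A]. Sparse matrices with degree at least $N^\varepsilon$ are treated in [HLY]; see [HK] for recent work on Erdős–Rényi graphs. Bourgade and Huang [BH] give a general criterion through loop equations.

### 1.3 Results

**Theorem 1 (invariant ensembles).** Let $\beta\in\{1,2,4\}$. Let $V:\mathbb R\to\mathbb R$ be continuous with $V(x)/\log|x|\to\infty$ as $|x|\to\infty$, and let $H$ have density proportional to $\exp(-\frac{\beta N}{2}\operatorname{tr}V(H))$. Suppose $V$ has a Lipschitz derivative near $E$. Then the equilibrium measure has a continuous density $\rho$ near $E$. If $\rho(E)>0$, then
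$$W^*G(E)W\ \Rightarrow\ -\tfrac12V'(E)\,I+\pi\rho(E)\,\mathsf C_M ,$$
both for Gaussian $W$ and for every deterministic $W$ with $W^*W=I$.

There is no assumption on the number of cuts or on the spectral edges.

A *Wigner matrix* here has independent entries on and above the diagonal. The diagonal entries are real, identically distributed, and tend to $0$ in probability. The entries above the diagonal are copies of an $\mathbb F$-valued variable $h=h^{(N)}$ such that
$$\mathbb Eh=0,\quad N\mathbb E|h|^2=1,\quad N\operatorname{Cov}(h)\to\beta^{-1}I_\beta,\quad N\mathbb E\big[|h|^2;|h|>\varepsilon\big]\to0\ \ \forall\varepsilon>0. \tag{W}$$
The covariance is that of $h$ as a vector in $\mathbb R^\beta$. The last requirement is Lindeberg's condition.

**Theorem 2 (Wigner matrices).** Let $\beta\in\{1,2,4\}$ and assume (W).

**(a)** For every $\kappa>0$ there is a constant $C_*$ with the following property. Suppose that for large $N$
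$$N\,\mathbb E\big[|h|^2;\ |h|^2\le (C_*\log N)^{-1}\big]\ge\tfrac12 . \tag{D}$$
Then for each $|E|\le2-\kappa$, the matrix $H-E$ is invertible with probability tending to one, and
$$\big(G_{ij}(E)\big)_{i,j\le M}\ \Rightarrow\ -\tfrac E2\,I+\tfrac12\sqrt{4-E^2}\;\mathsf C_M . \tag{1}$$
The same limit holds for $W^*G(E)W$ with Gaussian $W$. In particular, these conclusions hold at every $E\in(-2,2)$ when $h=X/\sqrt N$ and $X$ is any fixed centred variable with covariance $\beta^{-1}I_\beta$.

**(b)** Without (D), the Lévy–Prokhorov distance between the laws of the two sides of (1) tends to zero in Lebesgue measure, as a function of $E\in(-2,2)$.

**Corollary 3.** Under the hypotheses of Theorem 1 or Theorem 2(a), the point process $\sum_k\delta_{N\rho(E)(\lambda_k-E)}$ converges in distribution to Sine$_\beta$ with unit intensity. In the Wigner case $\rho$ is the semicircle density. Under (W) alone, each Laplace functional converges to that of Sine$_\beta$ in Lebesgue measure on $(-2,2)$.

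For example, let the diagonal be zero, and let $h=\pm(Np)^{-1/2}$ with probability $p/2$ each and $h=0$ otherwise. Part (b) applies whenever $Np\to\infty$, however slowly. Part (a) applies when $Np\ge C_*\log N$. This order is sharp: if $Np\le(1-\varepsilon)\log N$, then $H$ has zero rows with high probability, so (a) fails at $E=0$.

Inequivalent channels are covered by replacing $W$ with $W\Gamma^{1/2}$ for a fixed $\Gamma>0$. The Poisson kernel for the scattering matrix then follows from Brouwer's change of variables [B].

The main new statements are Theorem 1 for $\beta=1,4$, Theorem 2, and the finite-variance and Lindeberg cases of Corollary 3. I claim no novelty for unitary invariant ensembles, and the Bernoulli case of Corollary 3 under (D) may overlap with [HK]. All limits are in distribution, without rates. Arbitrary deterministic $W$ are not treated for Wigner matrices.

### 1.4 Method and inputs

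We characterize the Cauchy law by invariance of the scattering matrix under traceless phase shifts (Section 2). For invariant ensembles, this invariance comes from one integration by parts. For Wigner matrices, it comes from removing one row and applying the central limit theorem. No eigenvalue universality theorem is used.

Several ingredients have precedents.

- The independent phases in Section 2 are a form of the decompositions in [H, N, BHNY].
- Section 3 uses a matrix-valued loop equation; compare [BH].
- The bootstrap in Section 4 descends from [ESY].
- The row removal in Section 5 is one step of tridiagonalization [T].
- The preprint [O] on regular graphs also combines a discrete symmetry with Gaussian rotation invariance. It then identifies the limit through Dyson Brownian motion.
- Recovering eigenvalues from finite blocks is an idea from [OV, BO].

Besides textbook facts, we use four results.

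**(I1)** [H, B] The upper left $M\times M$ corner of $\mathsf C_L$ has the law of $\mathsf C_M$. The matrix $(\mathsf C_L-i)(\mathsf C_L+i)^{-1}$ follows Dyson's circular ensemble. In particular, its law is invariant under all maps
$$T_A:S\mapsto e^{iA}Se^{iA},\qquad A\in\mathrm{Herm}_L .$$

**(I2)** [AGZ, Theorem 2.6.1] In Theorem 1, the empirical spectral measure $\mu_N$ converges weakly in probability to the equilibrium measure $\mu$. This is the unique minimizer of $\int V d\mu-\iint\log|x-y|\,d\mu\, d\mu$. It has compact support and no atoms.

**(I3)** (Hanson–Wright [RV]) If $\epsilon$ is a vector of independent symmetric signs and $0\le B\le I$ is real symmetric, then $\mathbb P(\epsilon^TB\epsilon\le\frac12\operatorname{tr}B)\le2e^{-c\operatorname{tr}B}$.

**(I4)** [VV] The unfolded bulk eigenvalues of the Gaussian ensembles converge in distribution to Sine$_\beta$. This is used only to name the limit in Corollary 3.

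## 2. A characterization of the Cauchy law

For $m=a+i\sigma$ with $\sigma>0$, put $S(K)=(K-m)(K-\bar m)^{-1}$. This maps $\mathrm{Herm}_L$ homeomorphically onto the dense open subset $\Omega=\{\det(1-S)\ne0\}$ of the compact set $\mathcal S_L=\{e^{2iB}:B\in\mathrm{Herm}_L\}$.

**Lemma 4.** Let $K_{N,L}\in\mathrm{Herm}_L$, $L\ge M$, be random matrices with upper left corner $K_{N,M}$. Suppose that for every $L>M$, every subsequential limit law of $S(K_{N,L})$ is invariant under all $T_A$ with $\operatorname{tr}A=0$. Then $K_{N,M}\Rightarrow aI+\sigma\mathsf C_M$.

*Proof.* We may take $m=i$. Let $\mathcal G$ be the closure of the group generated by the $T_A$ with $\operatorname{tr} A=0$. It is a compact connected Lie group of linear isometries, and it preserves $\mathcal S_L$.

*Orbits.* The orbit of $e^{2iB}$ contains $e^{2i\operatorname{tr}B/L}I$. Adding $\pi$ to one eigenvalue of $B$ does not change $e^{2iB}$. Hence
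$$\operatorname{tr}B\equiv\operatorname{tr}B'\pmod\pi\quad\Longrightarrow\quad e^{2iB}\text{ and }e^{2iB'}\text{ lie in one orbit}. \tag{2}$$
Since $L\ge2$, every orbit meets $\Omega$. The function $g\mapsto\det(1-gS)$ is real analytic on $\mathcal G$. So for every $S$, we have $gS\in\Omega$ for Haar almost every $g$.

Fix a bounded continuous $f$ on $\mathrm{Herm}_M$. Define $F(S(K))$ to be $f$ of the corner of $K$, and set $F=0$ off $\Omega$. By dominated convergence, $\bar F(S)=\int F(gS)\,dg$ is continuous. Any $\mathcal G$-invariant law $\nu$ satisfies $\nu(\Omega)=1$ and $\int Fd\nu=\int\bar Fd\nu$. Thus all limit points of $\mathbb Ef(K_{N,M})$ lie between $\min\bar F$ and $\max\bar F$. It suffices to prove
$$\sup_{\mathcal S_L}|\bar F-\mathbb Ef(\mathsf C_M)|\to0\qquad(L\to\infty). \tag{3}$$

*The total phase.* Realize the $\mathsf C_j$, $j\le L$, as corners of $\mathsf C_L$. Let $D_j=\prod(x+i)$, with the product over the eigenvalues $x$ of $\mathsf C_j$, and let $\Theta_j=\arg D_j$ modulo $\pi$. Write the last column of $\mathsf C_{j+1}$ as $(v,t)$. The Schur complement formula gives
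$$D_{j+1}=\pm D_j\xi,\qquad \xi=t+i-v^*(\mathsf C_j+i)^{-1}v .$$
Given $\mathsf C_j$ and $v$, the number $\operatorname{Im}\xi>0$ is fixed, and $\operatorname{Re}\xi$ has density proportional to $|\xi|^{-\beta j-2}$. So $\theta_j=\arg\xi$ has density proportional to $\sin^{\beta j}\theta$ on $(0,\pi)$, independently of $\mathsf C_j$. Therefore
$$\Theta_L=\Theta_M+\theta_M+\dots+\theta_{L-1},$$
where the $\theta_j$ are independent of each other and of $\mathsf C_M$.

For fixed $k\neq0$, Laplace's method gives $|\mathbb Ee^{2ik\theta_j}|=1-(2k^2+o(1))/(\beta j)$. So every nonzero Fourier coefficient of $\theta_M+\dots+\theta_{L-1}$ tends to zero. These coefficients are dominated by the summable sequence $|\mathbb Ee^{2ik\theta_M}\,\mathbb Ee^{2ik\theta_{M+1}}|$. Hence the density $p_L$ of the sum, relative to the uniform law on $\mathbb R/\pi\mathbb Z$, tends to $1$ uniformly. It follows that, uniformly in $\theta$,
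$$\mathbb E[f(\mathsf C_M)\mid\Theta_L=\theta]=\frac{\mathbb E[f(\mathsf C_M)p_L(\theta-\Theta_M)]}{\mathbb E\,p_L(\theta-\Theta_M)}\to\mathbb Ef(\mathsf C_M).$$

By (I1), $\bar F(S(\mathsf C_L))$ is the conditional expectation of $f(\mathsf C_M)$ given the $\mathcal G$-invariant σ-field. By (2), that σ-field is contained in the one generated by $\Theta_L$. This proves (3) with an essential supremum. Since $\bar F$ is continuous and $S(\mathsf C_L)$ has full support, (3) follows. ∎

## 3. Proof of Theorem 1

A Gaussian $W$ equals $W_0(W^*W)^{1/2}$, where $W_0$ is an orthonormal frame independent of $H$, and $W^*W\to I$ in probability. The law of $W_0^*G(E)W_0$ does not depend on the frame. So it suffices to treat Gaussian $W$. We take $L$ columns and verify the hypothesis of Lemma 4.

Choose a real $\chi\in C_c^\infty$, equal to $1$ near $E$ and supported in an open interval where $V'$ is Lipschitz. Put $\chi[x,y]=(\chi(x)-\chi(y))/(x-y)$ and
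$$f=\tfrac12\chi^2V'-\chi\int\chi[\cdot,y]\,d\mu(y),$$
$$f_N=\tfrac12\chi^2V'-\chi\int\chi[\cdot,y]\,d\mu_N(y)+\frac{1-2/\beta}{N}\chi\chi' .$$
These functions are bounded and Lipschitz, with deterministic constants independent of $N$. By (I2), $f_N\to f$ uniformly, in probability.

**Step 1: the density.** Varying $\mu$ along a smooth vector field $u$ supported in $\operatorname{supp}\chi$ gives
$$\iint\frac{u(x)-u(y)}{x-y}\,d\mu\, d\mu=\int V'u\,d\mu .$$
For $u(y)=\chi(y)^2/(y-z)$ with $\operatorname{Im}z>0$, this rearranges to
$$\Big(\int\frac{\chi(y)\,d\mu(y)}{y-z}\Big)^2+2\int\frac{f(y)\,d\mu(y)}{y-z}=0. \tag{4}$$
For $z=x+i\eta$ with $x$ near $E$, define
$$c_1=\int\frac{1-\chi(y)}{y-z}d\mu,\qquad c_2=\int\frac{f(y)-f(x)}{y-z}d\mu,$$
$$a=c_1-f(x),\qquad b=c_1^2+2c_2-a^2 .$$
Then (4) says $(m_\mu(z)-a)^2=-b$, where $m_\mu$ is the Stieltjes transform of $\mu$.

The functions $c_1,c_2$ are bounded. Since $\mu$ has no atoms, they extend continuously to $\eta=0$, with real values. So $m_\mu$ is bounded near $E$, and $\mu$ has the continuous density $\rho=\sqrt{b_+}/\pi$ there.

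From now on, evaluate $c_1,c_2,a,b$ at $z=E$. We have $f(E)=\frac12V'(E)+c_1$. Thus
$$a=-\tfrac12V'(E),\qquad b=\sigma^2,\quad\text{where }\sigma=\pi\rho(E).$$
Put $m=a+i\sigma$.

**Step 2: a divergence-free vector field.** Diagonalizing $H$ gives
$$K=W^*G(z)W=\sum_i\frac{P_i}{\lambda_i-z},\qquad P_i=w_iw_i^*,\quad w_i\in\mathbb F^L .$$
The joint density of the $\lambda_i$ and $w_i$ is
$$p\propto\prod_{i<j}|\lambda_i-\lambda_j|^\beta\exp\Big(-\frac{\beta N}2\sum_i\big(V(\lambda_i)+|w_i|^2\big)\Big).$$
Fix a traceless $A\in\mathrm{Herm}_L$. Write $\chi_i=\chi(\lambda_i)$ and $\alpha_i=w_i^*Aw_i\in\mathbb R$. Define a vector field $\delta$ by
$$\delta\lambda_i=-\chi_i^2\alpha_i,\qquad \delta w_i=\sum_{j\ne i}\frac{\chi_i\chi_j}{\lambda_j-\lambda_i}P_jAw_i+f_N(\lambda_i)Aw_i .$$
The real trace of the map $w\mapsto Bw$ is $\beta\operatorname{Re}\operatorname{tr}B$. There are three contributions to $p^{-1}\operatorname{div}(p\,\delta)$.

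- The components $\delta\lambda_i$ give
$$\sum_i\alpha_i\Big(-2\chi_i\chi'(\lambda_i)-\beta\sum_{j\neq i}\frac{\chi_i^2}{\lambda_i-\lambda_j}+\frac{\beta N}2\chi_i^2V'(\lambda_i)\Big).$$
- The sums in $\delta w_i$ give $\beta\sum_{i\ne j}\alpha_i\chi_i\chi_j/(\lambda_i-\lambda_j)$. Their contribution through the Gaussian weight vanishes, because $\operatorname{Re}\operatorname{tr}(P_iP_jA)$ is symmetric in $i,j$.
- The last terms in $\delta w_i$ give $-\beta N\sum_i\alpha_if_N(\lambda_i)$, because $\operatorname{tr}A=0$.

By the definition of $f_N$, the total is zero.

Next we compute $\delta K$. For $i\ne j$, the coefficient of $P_iAP_j$ is
$$\frac{\chi_i\chi_j}{\lambda_j-\lambda_i}\Big(\frac1{\lambda_i-z}-\frac1{\lambda_j-z}\Big)=\frac{\chi_i\chi_j}{(\lambda_i-z)(\lambda_j-z)} .$$
The components $\delta\lambda_i$ supply the terms $i=j$, since $\alpha_iP_i=P_iAP_i$. Therefore
$$\delta K=(K-D_1)A(K-D_1)+f_N(E)(AK+KA)+AD_2+D_2A, \tag{5}$$
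where
$$D_1=\sum_i\frac{1-\chi_i}{\lambda_i-z}P_i,\qquad D_2=\sum_i\frac{f_N(\lambda_i)-f_N(E)}{\lambda_i-z}P_i .$$

**Step 3: the limit.** Take $z=E+i\eta$ with $\eta>0$. Then $Q=(K-\bar m)^{-1}$ has norm at most $1/\sigma$, and $QK$ is bounded. Also $S=S(K)=1-2i\sigma Q$ satisfies $\delta S=2i\sigma\,Q\,\delta K\,Q$. For a smooth function $F$ of the real and imaginary parts of the entries of $S$, integration by parts gives
$$\mathbb E\,dF(S)[\delta S]=0. \tag{6}$$
Indeed, $p\,\delta\lambda_i$ is Lipschitz and compactly supported in $\lambda_i$. Everything has Gaussian decay in $w$, and the Vandermonde factor absorbs each $(\lambda_i-\lambda_j)^{-1}$.

The scalar coefficients in $D_1,D_2$ are uniformly bounded. So (6) extends to $\eta=0$ by dominated convergence. At $\eta=0$, the entries of $D_1,D_2$ have variance $O(1/N)$ given the eigenvalues. By (I2) and $\mu(\{E\})=0$, we get $D_1\to c_1I$ and $D_2\to c_2I$ in $L^2$.

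Replacing $D_1,D_2,f_N(E)$ by their limits turns (5) into
$$(K-a)A(K-a)+\sigma^2A=\tfrac12\big[(K-m)A(K-\bar m)+(K-\bar m)A(K-m)\big].$$
Since $Q$ and $QK$ are bounded, $\delta S=i\sigma(AS+SA)+o(1)$ in $L^1$. Every limit law $\nu$ of $S$ therefore satisfies $\int dF(S)[i(AS+SA)]\,d\nu=0$. Applying this to $F\circ T_{tA}$ shows that $\nu$ is $T_A$-invariant. Lemma 4 completes the proof. ∎

## 4. A local law under Lindeberg's condition

Assume (W) and $|E|\le2-\kappa$. Constants $c,C$ depend only on $\kappa$ and $\beta$, and $N$ is large. Let $m(z)$ be the Stieltjes transform of the semicircle law, so that $m+1/m=-z$ and $|m|\le1$. Choose $\sigma_0\in(0,1]$, depending only on $\kappa$, such that $\operatorname{Im}m(E+i\eta)\ge\sigma_0$ for $0\le\eta\le1$.

A superscript $(T)$ means that the rows and columns in a set $T$ of bounded size are deleted. Diagonal resolvent entries and the forms $w^*Gw$ are complex scalars for every $\beta$. For $\beta=4$, the modulus of a $2\times2$ block means its Hilbert–Schmidt norm, normalized by $|1|=1$.

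Let $z=E+i\eta$, and let $w$ be column $v$ of $H$ without its diagonal entry. We use the standard relations
$$G_{vv}^{-1}=H_{vv}-z-w^*G^{(v)}w,\qquad G_{vj}=-G_{vv}\,w^*G^{(v)}e_j\quad(j\ne v), \tag{7}$$
$$\sum_j|G_{ij}|^2=\sum_j|G_{ji}|^2=\frac{\operatorname{Im}G_{ii}}\eta,\qquad\sum_{i\ne v}|G_{ii}-G^{(v)}_{ii}|\le\frac2\eta. \tag{8}$$
For $s\ge1$ we also have, as quadratic forms,
$$s^{-1}\operatorname{Im}G(E+i\eta)\le\operatorname{Im}G(E+is\eta)\le s\operatorname{Im}G(E+i\eta). \tag{9}$$

Define
$$\psi(t)=N\,\mathbb E\min(t|h|^2,1).$$
This function is concave and nondecreasing, with $\psi(t)\le t$. By (W), $\psi(t)\to t$ for each fixed $t$. If $h'$ is an independent copy of $h$, then
$$N\,\mathbb E\min(t|h-h'|^2,1)\ge\psi(t)/34\qquad(t\le N). \tag{10}$$
To see this, put $\xi=\sqrt t\,h$ and let $N\delta$ be the left side. We may assume $\delta\le\frac12$. Some $b\in\mathbb F$ satisfies $\mathbb E\min(|\xi-b|^2,1)\le\delta$. Since $\mathbb E\xi=0$ and $\mathbb E|\xi|^2\le1$, splitting at $|\xi-b|=1$ gives $|b|\le\mathbb E|\xi-b|\le2\sqrt\delta+|b|\delta$. So $|b|\le4\sqrt\delta$, and $\mathbb E\min(|\xi|^2,1)\le2\delta+2|b|^2\le34\delta$.

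### 4.1 Tail bounds

**Lemma 5.** Let $w$ have at most $N$ independent entries, each distributed as $h$ or $\bar h$. Let $B$ be a deterministic Hermitian matrix over $\mathbb F$ with $0\le B\le N/s$. Suppose $B_{ii}\ge a_0:=\sigma_0/2$ on a set $J$ of at least $N/2$ indices. Then for $0<t\le N$,
$$\mathbb P(w^*Bw\le1/t)\le Ce^{-c\min(\psi(t),s)} .$$

*Proof.* Let $Y=w-w'$, where $w'$ is an independent copy of $w$. The square of the probability is at most $\mathbb P(tY^*BY\le4)$.

Multiplying the $Y_i$ by independent signs $\epsilon_i$ preserves the law of $Y$. It turns $tY^*BY$ into $\epsilon^TB_Y\epsilon$, where $B_Y=t\operatorname{diag}(Y)^*B\operatorname{diag}(Y)$. Put $\phi(x)=x/(1+x)$. Since $B_Y\ge\phi(B_Y)$, applying (I3) to the entrywise real part of $\phi(B_Y)$ gives
$$\mathbb P(tY^*BY\le4)\le C\,\mathbb Ee^{-c\operatorname{tr}\phi(B_Y)} .$$

For $i\in J$ define the unit vector $u_i=B^{1/2}e_i/\sqrt{B_{ii}}$ and the number $y_i=a_0\min(t|Y_i|^2,1)$. The nonzero eigenvalues of $B_Y$ are those of $t\sum_i|Y_i|^2B^{1/2}e_ie_i^*B^{1/2}$. Hence
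$$\operatorname{tr}\phi(B_Y)\ge Z:=\operatorname{tr}\phi\Big(\sum_{i\in J}y_iu_iu_i^*\Big).$$
The $y_i$ are independent and identically distributed. By (10), their mean $\bar y$ is at least $c\psi(t)/N$. Also $\sum_J u_iu_i^*\le N/(a_0s)$.

Add the terms $y_iu_iu_i^*$ in uniformly random order. Let $Q_k$ be the partial sums and $Z_k=\operatorname{tr}\phi(Q_k)$. If the next term is $yuu^*$, then
$$1\ge Z_{k+1}-Z_k=\frac{y\,u^*(1+Q_k)^{-2}u}{1+y\,u^*(1+Q_k)^{-1}u}\ge\frac y2\big(1-2u^*\phi(Q_k)u\big).$$
For $k\le|J|/2$, the average of $u^*\phi(Q_k)u$ over the unused indices is at most $4Z_k/(a_0s)$. So while $Z_k\le a_0s/16$, the increment has conditional mean at least $\bar y/4$. Then $e^{-(Z_{k+1}-Z_k)}$ has conditional mean at most $1-\bar y/8$.

The sequence $Z_k$ is nondecreasing, so iteration gives $\mathbb Ee^{-Z}\le e^{-a_0s/16}+e^{-N\bar y/32}$. Jensen's inequality finishes the proof. ∎

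Define
$$\Lambda^{(T)}(\eta)=\frac1N\sum_{i\notin T}\min\big(1,|G^{(T)}_{ii}(E+i\eta)-m(E+i\eta)|\big),\qquad\Lambda=\Lambda^{(\emptyset)} .$$
Since $\eta|\partial_\eta G_{ii}|\le\operatorname{Im}G_{ii}$, and likewise for $m$, this function is $3$-Lipschitz in $\log\eta$. By (8),
$$|\Lambda^{(T)}(\eta)-\Lambda^{(T\cup i)}(\eta)|\le\frac2{N\eta}+\frac1N . \tag{11}$$
Call $H^{(T)}$ *good at $\eta$* if $\Lambda^{(T)}(\eta')\le\sigma_0/8$ whenever $\eta\le\eta'\le1$. At each such $\eta'$, at least $N/2$ indices satisfy $|G^{(T)}_{ii}-m|\le\sigma_0/2$.

**Lemma 6.** Let $\eta\ge1/N$. On the event that $H^{(T\cup i)}$ is good at $\eta$,
$$\mathbb E\big[\psi(|G^{(T)}_{ii}(E+i\eta)|)^3\,\big|\,H^{(T\cup i)}\big]\le C .$$
If (D) holds with $C_*$ large enough, the same bound holds for $|G^{(T)}_{ii}(E+i\eta)|^2$.

*Proof.* Let $1\le s\le t$. The event $|G_{ii}^{(T)}|\ge t$ is empty unless $t\le1/\eta$, and then $s\eta\le1$. By (7) and (9), this event implies $w^*Bw\le s/t$, where $B=\operatorname{Im}G^{(T\cup i)}(E+is\eta)$. Lemma 5 bounds its conditional probability by $Ce^{-c\min(\psi(t/s),s)}$.

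If $\psi(t)\ge1$, take $s=\sqrt{\psi(t)}$. Concavity gives the bound $Ce^{-c\sqrt{\psi(t)}}$, which proves the first claim.

Under (D) we have $\psi(u)\ge\frac12\min(u,C_*\log N)$. Taking $s=\sqrt t$ and integrating over $t\le N$ bounds the second moment by $C+CN^{2-cC_*/2}$. ∎

### 4.2 Quadratic forms

Call a random vector *admissible* if it has at most $N$ independent entries, each distributed as $\xi$ or $\bar\xi$, where $\xi=\xi^{(N)}$ satisfies (W) and
$$N\,\mathbb E\min(t|\xi|^2,1)\le2\psi(t)\qquad\text{for all }t>0.$$
Columns of $H$ without their diagonal entries are admissible.

For $R\ge2$, let $[x]_R$ be the nearest point to $x\in\mathbb C$ in the disc of radius $R$ about $0$. For a resolvent $G=G(E+i\eta)$ put
$$\mu_R=\frac1N\sum_i[G_{ii}]_R,\qquad\Psi=\frac1N\sum_i\psi(|G_{ii}|)^3 .$$

**Lemma 7.** Let $G$ be the resolvent of a deterministic Hermitian matrix over $\mathbb F$, with $N\eta\ge q\ge1$. Let $w$ be admissible. For fixed $R$,
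$$\mathbb E\min(1,|w^*Gw-\mu_R|)\le C(1+\Psi)(R^{-2}+q^{-1/2})+o(1),$$
where $o(1)$ is uniform in $G$.

*Proof.* Take $N$ so large that $\psi(R)\ge R/2$. Put $t_i=|G_{ii}|$, $J=\{i:t_i>R\}$, and
$$\theta=\frac1N\sum_{i\in J}\psi(t_i)\le\frac{4\Psi}{R^2} .$$
Let $\hat w_i=w_i1\{t_i|w_i|^2\le1\}$ for $i\in J$, and $\hat w_i=w_i$ otherwise.

Each of $\mathbb P(\hat w\ne w)$, $\mathbb E\sum_Jt_i|\hat w_i|^2$ and $R|J|/N$ is at most $2\theta$. Truncating at $|w_i|=\varepsilon$ gives
$$\mathbb E\Big|\sum_{i\notin J}(|w_i|^2-N^{-1})G_{ii}\Big|\le R\big(\varepsilon+2N\mathbb E[|\xi|^2;|\xi|>\varepsilon]\big).$$
Since $\varepsilon$ is arbitrary, the left side is $o(1)$. This handles the diagonal terms.

Let $G^\circ$ be the off-diagonal part of $G$, so that $\|G^\circ\|\le2/\eta$. Write $\hat w=\zeta+b$ with $b=\mathbb E\hat w$. Cauchy–Schwarz gives $\|b\|^2\le2\theta/N$. Thus $|b^*G^\circ b|\le4\theta/q$, and the two mixed terms have second moment at most $C\theta/q^2$.

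Finally, $t_i\mathbb E|\hat w_i|^2\le2\psi(t_i)/N$ for every $i$. So (8) gives
$$\mathbb E|\zeta^*G^\circ\zeta|^2\le\frac CN\sum_{i,j}\mathbb E|\hat w_i|^2\,|G_{ij}|^2\le\frac C{Nq}\sum_i\psi(t_i)\le\frac{C(1+\Psi)}q.\qquad∎$$

### 4.3 The local law

**Proposition 8.** Under (W), for every $\delta>0$,
$$\lim_{q\to\infty}\limsup_{N\to\infty}\sup_{|E|\le2-\kappa}\mathbb P\Big(\max_{q/N\le\eta\le1}\Lambda(\eta)>\delta\Big)=0 .$$

*Proof.* The error in Lemma 7 has no rate, so a union bound over scales is unavailable. We work instead at one random scale.

Assume $\delta\le\sigma_0/8$. Take a geometric grid $\eta_0>\dots>\eta_n=q/N$ with ratio $e^{\delta/12}$ and $8/\delta\le\eta_0\le16/\delta$. Let $\tau$ be uniform on $[\delta/4,\delta/2]$ and independent of $H$. Let $k(T)$ be the first $k$ with $\Lambda^{(T)}(\eta_k)>\tau$, or $n$ if there is none.

Since $\Lambda^{(T)}(\eta_0)\le\delta/4$, the Lipschitz bound gives
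$$\Lambda^{(T)}\le3\delta/4\quad\text{on }[\eta_{k(T)},\eta_0]. \tag{12}$$
For large $q$, (11) then shows that $H^{(T)}$ and every $H^{(T\cup i)}$ are good at $\eta_{k(T)}$.

*The stopping scale barely depends on one row.* Let $b_k=2/(N\eta_k)+1/N$. Given $T$ and $i$, call $k$ *ambiguous* if $|\Lambda^{(T\cup i)}(\eta_k)-\tau|\le b_k$. The expected number of ambiguous indices is at most $8\delta^{-1}\sum_kb_k\le C_\delta/q+o(1)$. By (11),
$$\mathbb P\big(k(T)\ne k(T\cup i)\big)\le C_\delta/q+o(1). \tag{13}$$

Let $\mathcal K$ consist of the ambiguous indices together with the first $k$ for which $\Lambda^{(T\cup i)}(\eta_k)>\tau+b_k$ (or $n$ if there is none). Then $k(T)\in\mathcal K$ always. The set $\mathcal K$ depends only on $H^{(T\cup i)}$ and $\tau$, and $\mathbb E|\mathcal K|\le2$ for large $q$ and $N$.

Sum Lemma 6 over those $k\in\mathcal K$ for which $H^{(T\cup i)}$ is good at $\eta_k$, and then average over $i$. This gives
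$$\mathbb E\,\Psi^{(T)}(\eta_{k(T)})\le C. \tag{14}$$

*The self-consistent equation.* Column $v$ is independent of $H^{(v)}$ and $k(\{v\})$. Apply Lemma 7 at the scale $\eta_{k(\{v\})}$, using (14). Then use (13) and (8) to pass from $H^{(v)}$ to $H$. At $z=E+i\eta_{k(\emptyset)}$ we obtain
$$G_{vv}^{-1}=-(z+\mu_R)+r_v,$$
$$\mathbb E\min(1,|r_v|)\le\varepsilon:=C(R^{-2}+q^{-1/2})+C_\delta/q+o(1).$$

Goodness gives $\operatorname{Im}(z+\mu_R)\ge\sigma_0/4$. Take $R\ge4/\sigma_0$ and put $g=-1/(z+\mu_R)$, so that $|g|\le R$. Then $\mathbb E\min(1,|G_{vv}-g|)\le C\varepsilon$. Averaging $[G_{vv}]_R$ over $v$ gives $\mathbb E|\mu_R-g|\le CR\varepsilon$. Now
$$\mu_R-g=\frac{(\mu_R-m)(\mu_R-1/m)}{(\mu_R-1/m)-m},\qquad\operatorname{Im}(\mu_R-1/m)\ge\operatorname{Im}(z+m)\ge\sigma_0 .$$
So $|\mu_R-m|\le C|\mu_R-g|$, and hence $\mathbb E\Lambda(\eta_{k(\emptyset)})\le CR\varepsilon$.

If $\Lambda(\eta_{k(\emptyset)})\le\delta/4$, then the threshold was never crossed and $k(\emptyset)=n$. By (12), the probability in the statement is at most $CR\varepsilon/\delta$. Let $N\to\infty$, then $q\to\infty$, then $R\to\infty$. ∎

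## 5. Proof of Theorem 2

Write $z_q=E+iq/N$.

### 5.1 Regular energies

For $|T|=j$, put $\gamma_i=\operatorname{Im}G^{(T)}_{ii}(z_1)$ and
$$u_{N,j}(E,\ell)=\mathbb E\min\Big(1,\frac1N\sum_i\gamma_i1\{\gamma_i>\ell\}\Big).$$
This depends on $T$ only through $j$. Call a sequence $E_N$ *regular* if it converges to a point of $(-2,2)$ and
$$\lim_{\ell\to\infty}\limsup_{N\to\infty}u_{N,j}(E_N,\ell)=0\qquad\text{for every }j.$$
Here and below, $N$ may run along a subsequence.

**Lemma 9.**

(a) Under (D), every constant sequence $E$ with $|E|\le2-\kappa$ is regular.

(b) Under (W), for each $\varepsilon\in(0,1)$ there are sets $\mathcal E_N\subset[-2+\varepsilon,2-\varepsilon]$ of measure at least $4-3\varepsilon$ such that every convergent sequence $E_N\in\mathcal E_N$ is regular.

*Proof.* (a) Let $\mathcal A_q$ be the event that $\Lambda\le\sigma_0/16$ on $[q/N,1]$. For large $q$, on $\mathcal A_q$ all minors with at most $j+1$ deleted rows are good at $q/N$. By Lemma 6 and (9),
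$$u_{N,j}(E,\ell)\le\mathbb P(\mathcal A_q^c)+Cq^2/\ell .$$
Now apply Proposition 8.

(b) Fix $i$ and put $f_q(E)=\operatorname{Im}G^{(T)}_{ii}(E+iq/N)$. Then $\int_{\mathbb R} f_q=\pi$. For $q>1$, $f_q$ is the convolution of $f_1$ with a Cauchy kernel that gives mass at least $\frac12$ to $[-q/N,q/N]$. If $|E'-E|\le q/N$, then $f_q(E')\ge f_q(E)/3\ge f_1(E)/(3q)$. Therefore
$$\int f_11\{f_1>12q\}\le2\int f_q1\{f_q>4\}\le4\Big(\pi-\int\min(f_q,2)\Big).$$
Average over $i$ and take expectations. By Proposition 8 and $\int_{-2}^2\operatorname{Im}m=\pi$, the right side tends to zero as $N\to\infty$ and then $q\to\infty$. Hence
$$\lim_{\ell\to\infty}\limsup_{N\to\infty}\int u_{N,j}(E,\ell)\,dE=0 .$$

Choose $\ell_p$, and then $p_N\to\infty$ slowly, so that $\sum_{j\le p}\int u_{N,j}(E,\ell_p)\,dE\le\varepsilon4^{-p}$ for $1\le p\le p_N$. Delete from $[-2+\varepsilon,2-\varepsilon]$ the energies where $\sum_{j\le p}u_{N,j}(E,\ell_p)>2^{-p}$ for some $p\le p_N$. The deleted set has measure at most $\varepsilon$, and the remaining sets have the required property. ∎

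By Lemma 9 and compactness, Theorem 2 follows from the next proposition.

**Proposition 10.** Let $E_N$ be regular, and let $m(E_N)\to a+i\sigma$. Then:

1. $H-E_N$ is invertible with probability tending to one.
2. Every $M\times M$ principal block of $G(E_N)$ converges in law to $aI+\sigma\mathsf C_M$, uniformly in the choice of indices.
3. For Gaussian $W$, the off-diagonal entries of $W^*G(E_N)W$ converge jointly to those of $\sigma\mathsf C_M$. Under the hypotheses of Theorem 2(a), the whole matrix converges to $aI+\sigma\mathsf C_M$.

### 5.2 Proof of Proposition 10

Write $E=E_N$ and $m=m(E_N)$. Let $H'=H^{(T)}$ be a minor with $|T|$ fixed, and let $G'$ be its resolvent. A *coupling* for $H'$ is a matrix $W$ with a fixed number of columns of two possible kinds:

- distinct coordinate vectors;
- admissible vectors, independent of each other and of $H'$.

All estimates below are uniform in the choice of $T$ and of the coordinates. For quantities depending on $N$ and $q$, write $X\approx Y$ if
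$$\lim_{q\to\infty}\limsup_{N\to\infty}\mathbb P(\|X-Y\|>\delta)=0\qquad\text{for every }\delta>0.$$
Call $X$ *bounded* if $\limsup_q\limsup_N\mathbb P(\|X\|>B)\to0$ as $B\to\infty$.

**Step 1: large microscopic heights.** We claim that every coupling satisfies
$$W^*G'(z_q)W\approx mI. \tag{15}$$
By Proposition 8, (11) and Lemma 6, the quantity $\Psi$ associated with $G'(z_q)$ is bounded. Also $\mu_R\approx m$ for each fixed $R$. Lemma 7, with $R\to\infty$ last, gives $w^*G'(z_q)w\approx m$ for admissible $w$. Applying this to a smaller minor and using (7) gives $G'_{jj}(z_q)\approx m$.

Put $m_N=N^{-1}\sum_iG'_{ii}(z_q)$. We show that $\operatorname{Im}m_N$ is bounded. For fixed $q$, regularity and (9) show that the indices with $\operatorname{Im}G'_{ii}>\ell$ contribute negligibly as $N\to\infty$ and then $\ell\to\infty$. For large $N$, the other indices satisfy $\operatorname{Im}G'_{ii}\le2\psi(|G'_{ii}|)$. They therefore contribute at most $2+2\Psi$.

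For independent admissible $w,\tilde w$, (8) gives
$$\mathbb E\big[|w^*G'\tilde w|^2\mid H'\big]\le\frac{C\operatorname{Im}m_N}q,$$
$$\mathbb E\big[|w^*G'e_j|^2+|e_j^*G'w|^2\mid H'\big]\le\frac{C\operatorname{Im}G'_{jj}}q .$$
The second bound and (7) also give $G'_{ij}(z_q)\approx0$ for $i\ne j$. This proves (15).

For Gaussian $W$, the same variance computation gives
$$W^*G'(z_q)W\approx m_NI. \tag{16}$$
Under (D), Lemma 6 shows that $N^{-1}\sum_i|G'_{ii}(z_q)|^2$ is bounded. In that case Proposition 8 gives $m_N\approx m$.

**Step 2: reduction to finitely many eigenvectors.** Let $\lambda_k,u_k$ be the eigenvalues and orthonormal eigenvectors of $H'$. Put $x_k=N(\lambda_k-E)$ and $g_k=\sqrt N\,W^*u_k$. For $0\le\varepsilon\le1\le q$ set
$$\varphi(x)=\frac1{x-i\varepsilon}-\frac1{x-iq} .$$
For $|x|>q^2$ we have $|\varphi(x)|\le\frac2q\cdot\frac{q^2}{x^2+q^4}$. So the terms with $|x_k|>q^2$ contribute at most $\frac2q\|\operatorname{Im}W^*G'(z_{q^2})W\|$ in norm to $W^*(G'(z_\varepsilon)-G'(z_q))W$. By (15), uniformly in $\varepsilon$,
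$$W^*G'(z_\varepsilon)W\approx mI+\sum_{|x_k|\le q^2}\varphi(x_k)\,g_kg_k^* . \tag{17}$$
For $\varepsilon=0$ this holds on the event that $H'-E$ is invertible.

Fix $q$ and let $r$ be the number of terms in the sum. We have
$$d_i:=N\sum_{|x_k|\le q^2}|u_k(i)|^2\le(1+q^4)\gamma_i,\qquad r=\frac1N\sum_id_i .$$
So $r$ is tight, by regularity.

Let $w$ be admissible. Given $H'$, the vector $(\sqrt N\,w^*u_k)_{|x_k|\le q^2}$ is a sum of independent centred vectors. By orthonormality, its real covariance is $\beta^{-1}I+o(1)$. Its Lindeberg sum at level $\delta$ is at most
$$\frac1N\sum_id_i1\{d_i>\ell\}+rN\,\mathbb E\big[|\xi|^2;|\xi|^2>\delta^2/\ell\big].$$
This tends to zero in probability as $N\to\infty$ and then $\ell\to\infty$. The central limit theorem gives:

> **(G)** For fixed $q$, conditionally on $H'$, the components of the $g_k$ in (17) that come from admissible columns are asymptotically independent standard $\mathbb F$-Gaussians. That is, the bounded-Lipschitz distance between the two laws tends to zero in probability.

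**Step 3: no eigenvalue is too close to $E$.** First, some eigenvalue is moderately close. If no $|x_k|$ is at most $q_0$, then $\operatorname{Im}G'_{jj}(z_{q_0/4})\le\frac12\operatorname{Im}G'_{jj}(z_{q_0})$. By (15), the probability of this event tends to zero as $N\to\infty$ and then $q_0\to\infty$.

Apply this observation and (17) to the minor $H^{(T\cup v)}$, with $W$ equal to column $v$. With $x_k,g_k$ referring to that minor, (7) gives
$$G'_{vv}(z_\varepsilon)^{-1}\approx-E-m-\sum_{|x_k|\le q^2}\varphi(x_k)|g_k|^2 .$$
If $|x_k|\le q_0$ and $q\ge4q_0\ge4$, then $|\varphi(x_k)|\ge1/(4q_0)$. For a standard Gaussian $g_k$, the term $\varphi(x_k)|g_k|^2$ then lies in any given disc of radius $2/B$ with probability at most $C\sqrt{q_0/B}$. Use (G), and let $N$, $q$, $B$, $q_0$ tend to infinity in that order. We obtain
$$\lim_{B\to\infty}\ \sup_{0<\varepsilon\le1}\ \limsup_{N\to\infty}\ \max_v\mathbb P\big(|G'_{vv}(z_\varepsilon)|>B\big)=0 .$$

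Return to the eigenvalues of $H'$. By (9), $\varepsilon\operatorname{Im}G'_{vv}(z_\varepsilon)\le\gamma_v$. Hence
$$\sum_k\frac{\varepsilon^2}{x_k^2+\varepsilon^2}=\frac1N\sum_v\varepsilon\operatorname{Im}G'_{vv}(z_\varepsilon)\le\frac1N\sum_v\min\big(\ell,\varepsilon|G'_{vv}(z_\varepsilon)|\big)+\frac1N\sum_v\gamma_v1\{\gamma_v>\ell\}.$$
The right side tends to zero in probability as $N\to\infty$, then $\varepsilon\to0$, then $\ell\to\infty$. Thus
$$\lim_{\varepsilon\to0}\limsup_{N\to\infty}\mathbb P\big(\min_k|x_k|\le\varepsilon\big)=0 .$$
This proves assertion 1, for $H$ and for its minors.

We can now use (17) with $\varepsilon=0$. For fixed $q$, the coefficients $\varphi(x_k)$ are tight. The components of $g_k$ that come from a coordinate vector $e_j$ depend only on $H'$. Their squared moduli are at most $(q^3+q)\operatorname{Im}G'_{jj}(z_q)$, which (15) controls. So (17) and (G) give three facts.

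- **(F1)** For every coupling, $W^*G'(E)W$ is tight.
- **(F2)** Replacing the admissible columns by other independent admissible columns changes its law by $o(1)$ in bounded-Lipschitz distance.
- **(F3)** If all $L$ columns are admissible, its limit laws are invariant under conjugation by $U(L,\mathbb F)$.

**Step 4: conjugation invariance for all couplings.** From now on, resolvents are evaluated at $E$. A principal block of $G'$ on an index set $J$ has the form
$$G'_J=\big(H_J-E-\hat W^*G^{(T\cup J)}\hat W\big)^{-1},$$
where $\hat W$ consists of the columns of $H$ indexed by $J$, restricted to $(T\cup J)^c$. These columns are admissible, and $H_J\to0$ in probability. By (F1), both $G'_J$ and its inverse are tight. By (F3), the limit laws of $G'_J$ are conjugation invariant.

This holds for every fixed size and every choice of $J=J_N$. By compactness and a diagonal argument, there is $p_N\to\infty$ such that
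$$\sup_{|J|\le p_N}\ \sup_{U\in U(|J|,\mathbb F)}d_{\rm BL}\big(G'_J,\ U^*G'_JU\big)\to0. \tag{18}$$
Here $d_{\rm BL}$ is the bounded-Lipschitz distance between laws, taken with respect to the operator norm.

Choose $d=d(N)\to\infty$ so slowly that $d=o(p_N)$, $d^2=o(N)$ and $\psi(d)\ge d/2$. Consider a vector with independent entries, each equal to $0$ with probability $1-d/N$ and otherwise uniform on the sphere of radius $d^{-1/2}$ in $\mathbb F$. This sparse vector is admissible, because $\min(t,d)\le2\psi(t)$.

Given a coupling with $L$ columns, use (F2) to replace its admissible columns by independent sparse vectors. With probability tending to one, the columns then have disjoint supports and norms $1+o(1)$, and their joint support $J$ has size at most $p_N$.

Condition on these columns and normalize them. They are then the first $L$ columns of some $U\in U(|J|,\mathbb F)$. By (18):

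- **(F4)** For every coupling, the law of $W^*G'W$ is within $o(1)$ of a mixture of laws of $L\times L$ principal blocks of $G'$. In particular, its limit laws are conjugation invariant.

**Step 5: removing a row shifts one phase.** Let $K$ be the block of $G$ on indices $i_1,\dots,i_L$, with $L\ge2$. Put $v=i_1$ and $H'=H^{(v)}$. Let $w$ be column $v$ of $H$ without its diagonal entry, and define
$$W=(w,e_{i_2},\dots,e_{i_L}),\qquad\tilde K=W^*G'W-H_{vv}e_1e_1^* .$$
Given $y$, solve $(H-E)X=\sum_be_{i_b}y_b$. The components of $X$ on $i_1,\dots,i_L$ form the vector $x=Ky$. The rows other than $v$ show that the restriction of $X$ to those rows is $G'W\tilde y$, where $\tilde y=(-x_1,y_2,\dots,y_L)$. Row $v$ then gives
$$\tilde x:=\tilde K\tilde y=(y_1+Ex_1,x_2,\dots,x_L).$$
We have $|m|=1$ and $E=-m-\bar m$. So with $D=\operatorname{diag}(-m,1,\dots,1)$,
$$\tilde x-m\tilde y=D^{-1}(x-my),\qquad\tilde x-\bar m\tilde y=D(x-\bar my).$$
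Since $S(K)$ maps $x-\bar my$ to $x-my$, we obtain the exact identity
$$S(K)=D\,S(\tilde K)\,D. \tag{19}$$

Let $\nu$ be a limit law of $S(K)$. Write the limit of $-m$ as $e^{i\theta}$, so that $\sin\theta\ne0$, and let $D$ now denote the limiting matrix. By (F4) and (19), $\nu$ is invariant under both families of maps
$$S\mapsto USU^*,\qquad S\mapsto DUD^{-1}\,S\,D^{-1}U^*D\qquad(U\in U(L,\mathbb F)).$$

The linear isometries preserving $\nu$ form a compact Lie group. Put $Y=e_1e_2^*-e_2e_1^*$ and $A=e_1e_2^*+e_2e_1^*$. Then
$$D^{\pm1}YD^{\mp1}=\cos\theta\,Y\pm i\sin\theta\,A .$$
Taking $U=e^{tY}$ shows that the Lie algebra of this group contains
$$S\mapsto YS-SY\qquad\text{and}\qquad S\mapsto\cos\theta\,(YS-SY)+i\sin\theta\,(AS+SA).$$
It therefore contains $S\mapsto i(AS+SA)$. By conjugation, it contains the same map with $A$ replaced by any $UAU^*$.

The matrix $A$ is conjugate to $\operatorname{diag}(1,-1,0,\dots,0)$, so its conjugates span the traceless part of $\mathrm{Herm}_L$. Thus $\nu$ is invariant under every traceless phase shift. Lemma 4 proves assertion 2. The convergence is uniform in the indices because they were allowed to depend on $N$.

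**Step 6: Gaussian couplings.** Take $T=\emptyset$. By assertion 2 and (F4), $W^*GW\Rightarrow aI+\sigma\mathsf C_M$ when all columns are admissible.

For Gaussian $W$, (16) shows that (17) holds with $m_N$ in place of $m$. The $g_k$ are then exactly independent standard Gaussians. Comparison with (G) proves the claim about off-diagonal entries. Under (D) we have $m_N\approx m$, so the whole matrix converges. This proves Proposition 10 and Theorem 2. ∎

## 6. Proof of Corollary 3

Work in the setting of Theorem 1, or along a regular sequence of energies. Put $\sigma=\pi\rho(E)$ and
$$y_k=\frac1{N\sigma(\lambda_k-E)},\qquad s_p=\sum_ky_k^p\quad(p\ge2).$$
For Gaussian $W$,
$$X=\sigma^{-1}W^*G(E)W=\sum_ky_kg_kg_k^*,$$
where the $g_k$ are independent standard Gaussian vectors, independent of $H$. For every $M$, the off-diagonal entries of $X$ converge jointly to those of $\mathsf C_M$.

Conditionally on $H$, we have $\mathbb E|X_{12}|^2=s_2$. The Marcinkiewicz–Zygmund inequality gives $\mathbb E|X_{12}|^{2p}\le C_ps_2^p$. Since $X_{12}$ is tight, the Paley–Zygmund inequality shows that $s_2$ is tight.

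The cyclic product $\operatorname{Re}(X_{12}X_{23}\cdots X_{p1})$ has conditional mean $s_p$ and conditional variance at most $C_ps_2^p$. Products on disjoint index sets are conditionally independent. So the average of $n$ such products approximates $s_p$ in probability as $n\to\infty$, uniformly for large $N$.

For fixed $n$, these averages converge jointly to the corresponding averages for a Cauchy matrix. Hence $(s_2,\dots,s_p)$ converges in law for every $p$, and the limit depends only on $\beta$.

For $\phi\in C_c(\mathbb R)$, the function $F(y)=y^{-2}\phi(1/(\pi y))$ is continuous and vanishes near $0$. Moreover,
$$\sum_k\phi\big(N\rho(E)(\lambda_k-E)\big)=\sum_ky_k^2F(y_k).$$
On the event $s_2\le B^2$, all $y_k$ lie in $[-B,B]$. Approximating $F$ within $\varepsilon$ by a polynomial on this interval changes the sum by at most $\varepsilon B^2$. So every such linear statistic converges in law, with a limit depending only on $\beta$ and $\phi$.

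The Gaussian ensembles are a special case of Theorem 1, so (I4) identifies this limit with the corresponding statistic of Sine$_\beta$. Thus the Laplace functionals converge, which proves convergence of the point processes. The last assertion of Corollary 3 follows from Lemma 9(b). ∎
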